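\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\ol}{\overline}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\li}{\langle}
\newcommand{\ri}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Prescribed scalar curvature between barriers]
{Closed hypersurfaces with prescribed scalar curvature between barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Spruck and Xiao solved the equation $\sigma_2(\kappa)=\psi(X,\nu)$ for starshaped hypersurfaces in space forms, assuming spherical barriers and a radial monotonicity of $\psi$. We show that barriers alone suffice. They may have any shape, and may lie in any Riemannian $(n+1)$-manifold with a strictly convex function. For $3\le n\le6$ we obtain a smooth closed embedded solution. In higher dimensions the solution is smooth outside a compact set of dimension less than $n-2$. The proof rests on a curvature estimate in which stability replaces starshapedness.
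\end{abstract}

\maketitle

\section{Introduction}

In \cite{SX}, Spruck and Xiao studied closed $2$-convex hypersurfaces $M$ of a space form $N^{n+1}$ with prescribed scalar curvature:
\be\label{i.1}
\sigma_2(\kappa(X))=\psi(X,\nu(X)),\qquad X\in M.
\ee
Extending a theorem of Guan, Ren and Wang \cite{GRW}, they bounded the curvature of strictly starshaped solutions. They deduced existence under two assumptions. The first is that two concentric spheres are barriers. The second is the monotonicity $\partial_\rho(\phi^2\psi)\le0$, where $d\rho^2+\phi^2(\rho)dz^2$ is the metric of $N$.

Monotonicity serves to keep the solution starshaped, and it appears throughout the subject; see \cite{TW}, \cite{CNS}, \cite{BLO} and \cite{JL}. The recent estimates of Yan \cite{Yan} and Yang \cite{Yang} for higher $\sigma_k$ again concern starshaped hypersurfaces, and the interior estimate of Qiu and Yan \cite{QY} for constant scalar curvature concerns graphs. Gerhardt \cite{Ge} needs only barriers, but he treats curvature functions such as $\sigma_n$, whose solutions are convex. For mean curvature, the regularity theory of minimal hypersurfaces shows that barriers suffice, with smooth solutions when $n\le6$; see \cite{AM} and \cite{E}. To our knowledge no such result was known for \eqref{i.1} with $n\geq3$.

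In this paper we prove one. Let $\Omega_-\Subset\Omega_+$ be nonempty precompact open sets in a Riemannian manifold $N^{n+1}$, with smooth boundaries $\Sigma_\pm$ and outer normals $\nu$. We call them \emph{barriers} for $\psi>0$ if
\begin{align}
&\Sigma_+\text{ is $2$-convex and }\sigma_2(\kappa)\ge\psi(X,\nu)\text{ on }\Sigma_+,\label{i.2}\\
&\sigma_2(\kappa)\le\psi(X,\nu)\text{ at those points of $\Sigma_-$ where it is $2$-convex.}\label{i.3}
\end{align}
Suppose that $\ol\Omega_+$ carries a strictly convex function, as it does in $\R^{n+1}$, $\mathbb H^{n+1}$, the open hemisphere and any Cartan--Hadamard manifold. Our main result, Theorem \ref{exist}, gives a solution of \eqref{i.1} between the barriers. It is a smooth closed embedded hypersurface if $3\le n\le6$. If $n\ge7$, it is smooth outside a compact set of Hausdorff dimension at most
\be\label{i.4}
d_n=n-\frac{n+1}{n-2}\Big(2+\frac4{\sqrt{n+1}}\Big)<n-2 .
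\ee
Even with spherical barriers there may be no solution that is starshaped about their center (Remark \ref{example}), so a different a priori estimate is needed. This is Theorem \ref{main} of section \ref{sec2}, which applies to stable solutions. We do not know whether the range $n\le6$ or the bound \eqref{i.4} is optimal, and we do not treat $\sigma_k$ for $k\ge3$.

We approximate the solution by steep graphs in $N\times\R$, as was done for mean curvature in \cite{SY}, \cite{AM} and \cite{E}. Our integral estimate is modelled on Schoen, Simon and Yau \cite{SSY}, and the combination of stability with De Giorgi iteration comes from Bellettini \cite{Be}. The new difficulty is that the linearized operator degenerates where one principal curvature is much larger than the others. We handle this with a Jacobi inequality of the kind used by Shankar and Yuan \cite{ShY}, a Hardy inequality, and Serre's determinant inequality \cite{Se} applied to the position vector and the normal together.

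\section{Prescribed scalar curvature}\label{sec2}

Throughout, $n\ge3$, all data are smooth, and closed hypersurfaces need not be connected. We fix a function $\Phi$ with positive definite Hessian on $\ol\Omega_+$, normalized by $\frac12\le\Phi\le1$. The shape operator of a hypersurface is $A=(h_{ij})=\ol\nabla\nu$, so spheres have positive curvature. Let $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$. A hypersurface is \emph{admissible}, or $2$-convex, if $\kappa\in\Gamma_2$.

We work with admissible hypersurfaces $G$ of dimension $m=n+1\ge4$ in $\ol\Omega_+\times\R$, and write $t$ for the coordinate on $\R$. They satisfy
\be\label{p.1}
\sigma_2(\kappa)=\Psi(X,\nu),\qquad \Psi\ge\Lambda^{-1},\quad |\Psi|_{C^2}\le\Lambda,
\ee
where the bounds are needed only along $G$. The positive constants $c,C$ depend on $n$, $\Lambda$, $\Phi$, the geometry of $N$ near $\ol\Omega_+$, and any exponents that have been fixed. Order the principal curvatures as $\kappa_1\ge\dots\ge\kappa_m$ and put
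\begin{gather*}
H=\sigma_1(\kappa),\qquad T=Hg-A,\qquad T_i=H-\kappa_i,\qquad P=\sum_iT_i\kappa_i^2,\\
Lf=\dv(T\nabla f),\qquad |\nabla f|_T^2=T(\nabla f,\nabla f),\qquad \mu=\Big(1+\sum_{i\ge2}\kappa_i^2\Big)^{1/2}.
\end{gather*}
Since $|A|^2=H^2-2\Psi$, we have $H\ge c$, $|A|<H$, $T>0$, and $\kappa_i\le H/\sqrt2$ for $i\ge2$. Also $\kappa_i^2+T_i^2/(m-1)\le(\kappa_i+T_i)^2$ and $(H+\kappa_1)T_1=\mu^2-1+2\Psi$. Hence
\be\label{p.2}
T_i\le\frac{2(m-1)}mH,\qquad T_i\ge\frac H4\ \ (i\ge2),\qquad \frac{c\mu^2}H\le T_1\le\frac{C\mu^2}H,
\ee
and consequently
\be\label{p.3}
cH\mu^2\le P\le CH\mu^2,\qquad \mu^2|\nabla f|^2\le CH|\nabla f|_T^2,\qquad\det T\ge cH^{m-2}.
\ee
By the Codazzi equation $\dv T=O(1)$, so $Lf=T^{ij}\nabla_{ij}f+O(|\nabla f|)$. Differentiating \eqref{p.1} gives $T^{ij}\nabla_lh_{ij}=O(H)$. Thus for a function $\varphi$ and a fixed vector field $Z$ on $N\times\R$,
\begin{gather}
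L\varphi=T^{ij}\ol\nabla_{ij}\varphi+O(|\ol\nabla\varphi|),\label{p.4}\\
\nabla\li Z,\nu\ri=AZ^\top+O(1),\qquad L\li Z,\nu\ri=-P\li Z,\nu\ri+O(\sqrt{PH}).\label{p.5}
\end{gather}
Since $\tr T-T_m\ge(m-3)H\geq H$, formula \eqref{p.4} gives
\be\label{p.6}
L\Phi\ge c_0H-C,
\ee
where $c_0>0$ depends only on $\Phi$.

We call $G$ \emph{$\Lambda$-stable} if it carries a smooth function $v>0$ with
\be\label{p.7}
Lv+Pv\le\Lambda(Hv+|\nabla v|).
\ee
The same definition applies to hypersurfaces of $N$. The linearization of the equation is $L+P$ plus terms of the size allowed on the right of \eqref{p.7}. So solutions that are stable in the usual sense are $\Lambda$-stable with a controlled $\Lambda$. By \eqref{p.3}, for each $\delta\in(0,1)$ we have
\be\label{p.8}
L\log v+(1-\delta)|\nabla\log v|_T^2+P\le C_\delta H.
\ee
Multiplying by $\phi^2$ and integrating by parts, we find for each $\delta>0$ and each compactly supported Lipschitz function $\phi$ that
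\be\label{p.9}
\int P\phi^2\le(1+\delta)\int|\nabla\phi|_T^2+C_\delta\int H\phi^2.
\ee

We can now state the curvature estimate. Fix $R\ge4$ with $16R^{-2}\le c_0$. We write $B_r$ for geodesic balls in $N\times\R$.

\begin{theorem}\label{main}
Let $G$ be an admissible $\Lambda$-stable hypersurface without boundary, properly immersed in $\ol\Omega_+\times(-R,R)$ and satisfying \eqref{p.1}. Let $2<s<2+4/\sqrt m$.
\begin{enumerate}
\item[(i)] We have $\displaystyle\int_{G\cap\{|t|<1\}}PH^s\le C\,|G|$.
\item[(ii)] Let $a>m-\frac{ms}{m-3}$ and $K_0>0$. There is $r_0>0$, depending only on $a$, $K_0$ and the data above, with the following property. If $r\le r_0$, $X_0\in\ol\Omega_+\times(-1,1)$ and
\[
\int_{G\cap B_r(X_0)}PH^s\le K_0r^a,
\]
then $H\le2r^{-m/(m-3)}$ on $G\cap B_{r/2}(X_0)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{closed}
Let $3\le n\le6$, and let $M$ be a closed immersed admissible $\Lambda$-stable solution of \eqref{i.1} in $\ol\Omega_+$, with $\psi\ge\Lambda^{-1}$ and $|\psi|_{C^2}\le\Lambda$. Then the principal curvatures of $M$ are bounded in terms of $\Lambda$, the area of $M$, and the ambient data.
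\end{corollary}
\begin{proof}
Apply the theorem to $G=M\times(-R,R)$. By (i), $\int_MPH^s\le C|M|$, so the hypothesis of (ii) holds with $a=1$. This exponent is allowed if $s>(m-1)(m-3)/m$. Such an $s$ exists for $m\le7$, because $24/7<2+4/\sqrt7$.
\end{proof}

The support function of a uniformly starshaped solution in a space form satisfies \eqref{p.7}. So in these dimensions the corollary contains the estimate of \cite{SX}. The rest of this section proves Theorem \ref{main}.

\subsection{A Jacobi inequality}
Put $z=\log H$, and fix $\theta$ with $1-\frac4m<\theta<1$. Stability is not used in this subsection.

\begin{lemma}\label{jacobi}
Almost everywhere on $G$,
\be\label{p.10}
Lz\ge-\theta|\nabla z|_T^2-P+c\,\frac{|\nabla\mu|^2}H-CH.
\ee
Without the $\nabla\mu$ term this holds everywhere. At points where $\kappa_m\ge-H/m$,
\be\label{p.11}
Lz\ge\tfrac14|\nabla z|_T^2-P-CH.
\ee
\end{lemma}
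\begin{proof}
We combine Simons' identity
\[
\Delta h_{ij}=\nabla_{ij}H+H(A^2)_{ij}-|A|^2h_{ij}+O(H)
\]
with $\Delta\sigma_2=T^{ij}\Delta h_{ij}+|\nabla H|^2-|\nabla A|^2$ and $\Delta[\Psi(X,\nu)]=O(|\nabla H|+H^2)$. This gives
\be\label{p.12}
LH+PH\ge|\nabla A|^2-|\nabla H|^2-C|\nabla H|-CH^2.
\ee
Work at a point, in a principal frame, and put $\tau_i=T_i/H$. We can write $\nabla_lh_{ij}=\xi_{ijl}+O(1)$, where $\xi$ is totally symmetric and
\be\label{p.13}
\sum_i\tau_i\xi_{iil}=0\quad\text{for every }l.
\ee
Indeed, symmetrizing $\nabla A$ changes it by $O(1)$. The sums in \eqref{p.13} are then $O(1)$, and they can be removed by changing the entries $\xi_{mml}$, since $\tau_m\ge1/4$. Let $\zeta_l=\sum_i\xi_{iil}$ and
\[
q=|\xi|^2-|\zeta|^2=\sum_lq_l+\sum_{i,j,l\text{ distinct}}\xi_{ijl}^2,\qquad q_l=\xi_{lll}^2+3\sum_{i\ne l}\xi_{iil}^2-\zeta_l^2.
\]

Fix $l$ and write $\tau=\tau_l$. By \eqref{p.13}, $\zeta_l=\sum_i(1-\beta\tau_i)\xi_{iil}$ for every $\beta\in\R$. Since $\sum\tau_i=m-1$ and $\sum\tau_i^2\le m-1$, the Cauchy--Schwarz inequality gives
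\[
3\zeta_l^2\le(q_l+\zeta_l^2)\big[m+2-2\beta(m-1+2\tau)+\beta^2(m-1+2\tau^2)\big].
\]
Minimizing in $\beta$, we obtain
\[
q_l\ge e(\tau)\,\tau\zeta_l^2,\qquad e(\tau)=\frac{4(m-1)-2(m-3)\tau}{3(m-1)-4(m-1)\tau+2m\tau^2}.
\]
The denominator is positive and convex, so the sets $\{e\ge\lambda\}$ with $\lambda>0$ are intervals. Moreover
\[
e(0)=\frac43,\qquad e\Big(1+\frac1m\Big)=\frac{2m+6/m}{m+1+6/m}\ge\frac43,\qquad e\Big(\frac{2(m-1)}m\Big)=\frac4m.
\]
By \eqref{p.2} we conclude that
\be\label{p.14}
q\ge\frac4m\sum_l\tau_l\zeta_l^2\ \text{ always},\qquad q\ge\frac43\sum_l\tau_l\zeta_l^2\ \text{ if }\kappa_m\ge-\frac Hm.
\ee

Next, \eqref{p.13} says that $H\zeta_l=\sum_i\kappa_i\xi_{iil}$. Hence $\zeta_l^2\le\sum_i\xi_{iil}^2$ and $q_l\ge2\sum_{i\ne l}\xi_{iil}^2$. For $l\ge2$, \eqref{p.13} bounds $\xi_{lll}$ by the other entries. Thus every entry of $\xi$ except $\xi_{111}$ is $O(\sqrt q)$. By \eqref{p.14} and \eqref{p.2},
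\[
|\xi_{111}|\le C\sqrt{q/\tau_1}\le CH\sqrt q.
\]
It follows from \eqref{p.12} that, for any $\delta>0$,
\be\label{p.15}
LH+PH\ge q-C|\xi|-CH^2\ge(1-\delta)q-C_\delta H^2.
\ee

The function $\mu$ is locally Lipschitz, and $|\nabla\mu|^2\le C(q+1)$ where it is differentiable. If $\kappa_1>\kappa_2$, this follows from $\mu\nabla_l\mu=\sum_{i\ge2}\kappa_i\nabla_lh_{ii}$. If $\kappa_1=\kappa_2$, then $\tau_1\ge1/4$, so $|\nabla A|^2\le C(q+1)$. Finally,
\[
Lz=\frac{LH}H-|\nabla z|_T^2,\qquad H|\nabla z|_T^2\le(1+\delta)\sum_l\tau_l\zeta_l^2+C_\delta.
\]
The lemma follows from \eqref{p.14} and \eqref{p.15} with $\delta$ small.
\end{proof}

\begin{lemma}\label{weight}
Let $\Theta\le1$ be a smooth function on $G$ with $|\nabla\Theta|\le C$ and $L\Theta\ge cH-C$. Let $\delta,K>0$. For all sufficiently large $\gamma$, the function $b=z+\gamma\log\Theta$ satisfies
\be\label{p.16}
Lb\ge-\theta|\nabla b|_T^2-(1+\delta)P+KH-C_{\gamma,\delta}\Theta^{-3}\quad\text{on }\{\Theta>0\}.
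\ee
\end{lemma}
\begin{proof}
We have $Lb\ge Lz+c\gamma H-C\gamma\Theta^{-1}-\gamma\Theta^{-2}|\nabla\Theta|_T^2$. For large $\gamma$, the term $c\gamma H$ dominates $KH$ and the term $CH$ of Lemma \ref{jacobi}. We distinguish two cases.

Case A. Suppose $\kappa_m\ge-H/m$. Then \eqref{p.16} follows from \eqref{p.11} and
\[
\gamma\Theta^{-2}|\nabla\Theta|_T^2=\gamma^{-1}|\nabla b-\nabla z|_T^2\le2\gamma^{-1}(|\nabla b|_T^2+|\nabla z|_T^2).
\]

Case B. Suppose $\kappa_m<-H/m$, so that $P\ge cH^3$. Use \eqref{p.10} with some $\theta'\in(1-\frac4m,\theta)$. Then
\[
\theta'|\nabla z|_T^2+\gamma\Theta^{-2}|\nabla\Theta|_T^2\le\theta|\nabla b|_T^2+C\gamma^2H\Theta^{-2}.
\]
By Young's inequality the last term is at most $\delta P+C_{\gamma,\delta}\Theta^{-3}$.
\end{proof}

\subsection{Integral estimates}
Put $p=s/2$. Since $(p-1)^2<4/m$, we can fix $\theta\in(1-\frac4m,1)$ and $\delta>0$ such that
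\be\label{p.17}
(1+\delta)^2p^2<2p-\theta-\delta.
\ee

\begin{proof}[Proof of Theorem \ref{main}(i)]
Take $\Theta=\Phi-2t^2/R^2$. Since $L(t^2)\le4H+C$, inequality \eqref{p.6} shows that Lemma \ref{weight} applies. The function $y=H^p\Theta_+^{p\gamma}$ has compact support and equals $e^{pb}$ where $\Theta>0$. Multiplying \eqref{p.16} by $y^2$ and integrating, we get
\[
(2p-\theta)\int y^2|\nabla b|_T^2+K\int Hy^2\le(1+\delta)\int Py^2+C\int\Theta^{-3}y^2.
\]
On the other hand, \eqref{p.9} gives
\[
\int Py^2\le(1+\delta)p^2\int y^2|\nabla b|_T^2+C_1\int Hy^2,
\]
with $C_1$ independent of $K$ and $\gamma$. Choose $K$ large and then $\gamma$ large. By \eqref{p.17} we obtain $\int(P+H)y^2\le C\int\Theta^{-3}y^2$. If $s\gamma\ge3(s+1)$, Young's inequality gives $C\Theta^{-3}y^2\le Hy^2+C'$. Hence $\int Py^2\le C|G|$. Since $\Theta\ge3/8$ for $|t|<1$, this proves (i).
\end{proof}

The next lemma is a truncated version of this argument. Its point is that $P$ appears on the right only where $H$ is comparable to the truncation level.

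\begin{lemma}\label{cacc}
There is a constant $D>1$ with the following property. Let $h>0$, let $y=(H/h)^p$, and let $\eta$ be a Lipschitz function with compact support. Then
\begin{multline}\label{p.18}
\int_{\{H>h\}}\eta^2\Big(y^2P+y^2|\nabla z|_T^2+(y^2-1)\frac{|\nabla\mu|^2}H\Big)\\
\le C\int_{\{h<H<Dh\}}\eta^2P+C\int_{\{H>h\}}Hy^2(\eta^2+|\nabla\eta|^2).
\end{multline}
\end{lemma}
\begin{proof}
Denote the last integral by $\mc R$, and put $\mc A=\int_{\{H>h\}}\eta^2y^2|\nabla z|_T^2$. Testing \eqref{p.10} with $(y^2-1)_+\eta^2$ gives
\be\label{p.19}
(2p-\theta-\delta)\mc A+c\int\eta^2(y^2-1)_+\frac{|\nabla\mu|^2}H\le\int\eta^2P(y^2-1)_++C\mc R.
\ee
Taking $\phi=(y-1)_+\eta$ in \eqref{p.9}, with a smaller $\delta$, gives
\[
\int\eta^2P(y-1)_+^2\le(1+\delta)p^2\mc A+C\mc R.
\]
By \eqref{p.17} there is therefore $\lambda<1$ with
\[
\int\eta^2P\big[(y-1)_+^2-\lambda(y^2-1)_+\big]\le C\mc R.
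\]
If $D$ is large, the bracket is at least $\frac12(1-\lambda)y^2$ where $H\ge Dh$. It is bounded where $h<H<Dh$. This bounds the first term of \eqref{p.18}, and \eqref{p.19} then bounds the other two.
\end{proof}

\subsection{Pointwise estimates}
We use two known inequalities. The first is the Michael--Simon inequality \cite{MS}. After an isometric embedding of a neighborhood of $\ol\Omega_+$ in Euclidean space, it gives
\be\label{p.20}
\Big(\int|f|^{\frac{2m}{m-2}}\Big)^{\frac{m-2}m}\le C\int|\nabla f|^2+H^2f^2
\ee
for compactly supported Lipschitz functions $f$ on $G$. The second is due to Serre \cite{Se}. If $\mathsf S$ is a smooth compactly supported field of nonnegative symmetric $m\times m$ matrices on $\R^m$, then
\be\label{p.21}
\int_{\R^m}(\det\mathsf S)^{\frac1{m-1}}\le C(m)\Big(\int_{\R^m}|\dv\mathsf S|\Big)^{\frac m{m-1}}.
\ee

\begin{lemma}\label{serre}
Let $F:G\to\R^m$ be smooth, and let $\phi\ge0$ be Lipschitz with compact support. Then
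\[
\int\big(\phi^m\det T\,|\det dF|\big)^{\frac1{m-1}}\le C(m)\Big(\sum_{i=1}^m\int|\nabla\phi|_T|\nabla F^i|_T+\phi\,|LF^i|\Big)^{\frac m{m-1}}.
\]
\end{lemma}
\begin{proof}
Let $\mathsf S^{ij}$ be the push forward under $F$ of the measure $\phi\,T(\nabla F^i,\nabla F^j)\,d\mathrm{vol}$. Then $\mathsf S$ is a nonnegative matrix valued measure. The divergence of its $i$th row is the push forward of $\dv(\phi T\nabla F^i)\,d\mathrm{vol}$. By the area formula, $\mathsf S$ dominates the measure with density
\[
\mathsf S_0(\,\cdot\,)=\sum_{X\in F^{-1}(\cdot),\ \det dF(X)\ne0}\frac{\phi\;dF\,T\,dF^{t}}{|\det dF|}(X).
\]
Apply \eqref{p.21} to mollifications of $\mathsf S$. By Fatou's lemma, $\int(\det\mathsf S_0)^{1/(m-1)}$ is bounded by the right side of the asserted inequality. The function $\det^{1/(m-1)}$ is superadditive on nonnegative matrices. So the area formula shows that this integral is at least the left side.
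\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $r$ be small, and put
\begin{gather*}
\ell=r^{-\frac m{m-3}}\ge r^{-1},\qquad W=(H/\ell)^s,\qquad h_j=(2-2^{-j})\ell,\qquad r_j=(1+2^{-j})\frac r2,\\
E_j=G\cap B_{r_j}(X_0)\cap\{H>h_j\},\\
I_j=\int_{E_j}PW,\qquad J_j=r^{-2}\int_{E_j}HW,\qquad Y_j=I_j+J_j.
\end{gather*}
Note that $W\ge1$ on $E_0$. It suffices to show that $Y_j\to0$, so we may assume that all $I_j$ are positive. We write $C_j$ for any constant of the form $C^{j+1}$. Lemma \ref{cacc} at the levels $h_j$ and $h_{j+2}$ gives
\begin{gather}
\int_{E_{j+1}}W|\nabla z|_T^2+\frac{|\nabla\mu|^2}H\le C_jY_j,\label{p.22}\\
I_{j+3}\le C\int_{E_{j+2}\cap\{H<2D\ell\}}P+C_jJ_{j+2}.\label{p.23}
\end{gather}
Multiplying a cutoff in space by a cutoff in $H$, we obtain a Lipschitz function $0\le f_0\le1$ such that $f_0=1$ on $E_{j+2}$, $f_0=0$ outside $E_{j+1}$, and
\[
|\nabla f_0|_T\le C_j(|\nabla z|_T+\sqrt H/r).
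\]

\emph{Step 1.} We claim that
\be\label{p.24}
\int_{E_{j+2}\cap\{H<2D\ell\}}P\le C_j(\ell^{m-3}I_j)^{\frac2{m+2}}\,Y_j.
\ee
Let $f=f_0\,\chi(H/\ell)$, where $0\le\chi\le1$ equals $1$ on $[0,2D]$ and vanishes on $[4D,\infty)$. On the support of $f$ we have $\ell\le H\le4D\ell$. By \eqref{p.22},
\[
\mc E:=\int|\nabla f|_T^2+Pf^2+\ell^{-1}f^2|\nabla\mu|^2\le C_jY_j.
\]
By \eqref{p.3},
\be\label{p.25}
\int|\nabla(\mu f)|^2+\ell^2(\mu f)^2\le C\ell\,\mc E.
\ee

We also need a Hardy inequality. Let $\mc B$ be a ball of radius $1/\ell$ centered in $B_r(X_0)$. Let $\varrho$ be the ambient distance from its center, and put $\Pi=\varrho^2+\ell^{-2}$ and $\varphi=\frac12\log\Pi$. We have
\[
\tr T-2T_m=(m-3)H+2\kappa_m\ge H-2\mu\ge\tfrac34H-4\mu^2/H,
\]
and $\Pi^{-1}\le H^2$ on the support of $f$. For small $r$, \eqref{p.4} therefore gives
\[
L\varphi\ge\frac{(1-Cr^2)\tr T-2T_m-Cr}\Pi\ge\frac H{2\Pi}-CP,\qquad|\nabla\varphi|_T^2\le\frac{2H}\Pi
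\]
on this support. Multiplying by $f^2$ and integrating by parts, we find $\int Hf^2/\Pi\le C\mc E$. In particular
\be\label{p.26}
\int_{G\cap\mc B}f^2\le C\ell^{-3}\mc E.
\ee

Now cover $B_r(X_0)$ by such balls $\mc B$, so that the doubled balls $2\mc B$ have bounded overlap. Put $e_{\mc B}=\int_{\mc B\cap\{f>0\}}\mu^2$. By \eqref{p.3}, $\sum e_{\mc B}\le CI_j/\ell$. For any $K>0$, the part of $\mc B\cap\{f>0\}$ where $\mu^2>K\ell^me_{\mc B}$ has measure at most $K^{-1}\ell^{-m}$. On this part we use H\"older's inequality, and \eqref{p.20} for $\mu f$ times a cutoff supported in $2\mc B$. On the remaining part we use \eqref{p.26}. The result is
\[
\int_{G\cap\mc B}(\mu f)^2\le CK^{-\frac2m}\ell^{-2}\int_{G\cap2\mc B}\big(|\nabla(\mu f)|^2+\ell^2(\mu f)^2\big)+CK\ell^{m-3}e_{\mc B}\,\mc E.
\]
Summing over $\mc B$ and using \eqref{p.25}, we get
\[
\int Pf^2\le C\ell\int(\mu f)^2\le C\big(K^{-\frac2m}+K\ell^{m-3}I_j\big)\mc E.
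\]
The choice $K=(\ell^{m-3}I_j)^{-m/(m+2)}$ proves \eqref{p.24}.

\emph{Step 2.} We claim that
\be\label{p.27}
J_{j+2}\le C_j\big(r^{2-2m}I_jY_j\big)^{\frac1{2m-2}}\,Y_j.
\ee
Let $x^1,\dots,x^{m+1}$ be normal coordinates at $X_0$, and let $\nu_i=\li\partial_{x^i},\nu\ri$. By \eqref{p.4} and \eqref{p.5},
\[
|\nabla x^i|_T^2+|Lx^i|\le CH,\qquad|\nabla\nu_i|_T^2+|L\nu_i|\le CP.
\]
Put $\omega=(I_j/Y_j)^{1/2}\le1$, and consider the finitely many maps
\[
F=\big(x^{i_1}/r,\dots,x^{i_{m-1}}/r,\ \nu_i/\omega\big).
\]
The gradients $\nabla x^i$ span $TG$ uniformly. On $E_0$ the function $H$ is large, so $\max_i|\nabla\nu_i|\ge cH$ by \eqref{p.5}. Hence at each point of $E_0$ one of these maps has $|\det dF|\ge cHr^{1-m}\omega^{-1}$.

Apply Lemma \ref{serre} to all the maps $F$, with $\phi=f_0W$. Since $\det T\ge cH^{m-2}$, we obtain
\[
r^{-1}\omega^{-\frac1{m-1}}\int H\phi^{\frac m{m-1}}\le C\bigg(\int\Big(\frac{\sqrt H}r+\frac{\sqrt P}\omega\Big)|\nabla\phi|_T+\Big(\frac Hr+\frac P\omega\Big)\phi\bigg)^{\frac m{m-1}}.
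\]
By \eqref{p.22}, $\int W^{-1}|\nabla\phi|_T^2\le C_jY_j$. Also
\[
\int_{E_j}W(r^{-2}H+\omega^{-2}P)=J_j+Y_j\le2Y_j.
\]
So the integral on the right is at most $C_jY_j$, by the Cauchy--Schwarz inequality. The integral on the left is at least $r^2J_{j+2}$. This proves \eqref{p.27}.

\emph{Step 3.} Put $\hat I_j=r^{-m}I_j=\ell^{m-3}I_j$ and $\hat Y_j=r^{2-m}Y_j$. Let $\alpha=a-m+\frac{ms}{m-3}>0$. By hypothesis $\hat I_0\le K_0r^\alpha$, and $\hat Y_0\le C\hat I_0$ because $H\le CP$. Both sequences are nonincreasing, and they are at most $1$ if $r$ is small. Combining \eqref{p.23}, \eqref{p.24} and \eqref{p.27} gives
\[
\hat Y_{j+3}\le C_j\,\hat I_j^{\frac1{2m-2}}\,\hat Y_j.
\]
Moreover
\[
\hat I_j\le\min\big(K_0r^\alpha,\ r^{-2}\hat Y_j\big)\le K_0^{\frac2{2+\alpha}}\,\hat Y_j^{\frac\alpha{2+\alpha}}.
\]
Thus $\hat Y_{j+3}\le C^{j+1}\hat Y_j^{1+\beta}$, where $\beta>0$ and $C$ do not depend on $r$. If $r$ is small enough, then $\hat Y_0\le CK_0r^\alpha$ is so small that this recursion forces $\hat Y_j\to0$.
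\end{proof}

\section{Lower order estimates}\label{sec3}

We now construct the graphs to which Theorem \ref{main} will be applied. In this section and the next, we assume that \eqref{i.2} and \eqref{i.3} hold with strict inequalities. Extend $\psi$ to a smooth positive function on the closed unit ball bundle over $\ol\Omega_+$. We evaluate it on unit vectors of $N\times\R$ by first projecting them to $TN$.

For a function $u$ on $\ol\Omega_+$, orient its graph $G$ by
\[
\nu=v\,(Du-\partial_t),\qquad v=(1+|Du|^2)^{-1/2},
\]
and write $\sigma_2[u]$ for its second mean curvature. For $\epsilon>0$ we consider the Dirichlet problem
\be\label{l.1}
\sigma_2[u]=e^{\epsilon u}\psi(x,\nu)\ \text{ in }\Omega_+,\qquad u=0\ \text{ on }\Sigma_+.
\ee
We use the following comparison. Suppose $u_1-u_2$ has an interior local maximum at a point where $u_1$ is admissible. Then at that point the normals agree, $u_2$ is admissible, and $\sigma_2[u_2]\ge\sigma_2[u_1]$.

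Let $\rho_\pm$ be the signed distance from $\Sigma_\pm$, negative in $\Omega_\pm$. If $\chi'>0$, the graph of $\chi(\rho_\pm)$ has principal curvatures
\be\label{l.2}
\frac{\chi'}{\sqrt{1+\chi'^2}}\,\kappa_i\quad(1\le i\le n),\qquad\frac{\chi''}{(1+\chi'^2)^{3/2}},
\ee
where the $\kappa_i$ belong to the level sets of $\rho_\pm$. For a small $d>0$ put
\begin{align*}
\underline u&=\log(1+\rho_+/d)&&\text{on }\{-d<\rho_+\le0\},\\
\ol u&=-\log(1-\rho_-/d)&&\text{on }\{-d\le\rho_-<d\}.
\end{align*}
In both cases $\chi'\ge1/(2d)$, and the last curvature in \eqref{l.2} is $O(d)$. The function that equals $\sigma_2$ on $\Gamma_2$ and zero elsewhere is continuous. So if $d$ is small, $\underline u$ is admissible with $\sigma_2[\underline u]>\psi$, and there is $c_1>0$ such that
\be\label{l.3}
\sigma_2[\ol u]<e^{-c_1}\psi\quad\text{wherever $\ol u$ is admissible.}
\ee
Extend $\ol u$ smoothly over $\Omega_-$. After enlarging $\psi$ over a compact subset of $\Omega_-$, we may assume that \eqref{l.3} holds there too. None of these choices depends on $\epsilon$.

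To start the continuity method, let $w$ be a regularized maximum of $\rho_+$ and $\delta(\Phi-2)$, with $\delta$ small. Since $\Gamma_2$ is convex, $D^2w\in\Gamma_2$ on $\ol\Omega_+$. Also $w<0$ in $\Omega_+$, and $w=\rho_+$ near $\Sigma_+$. A small positive multiple $u_0$ of $w$ is admissible and satisfies $\psi_0:=e^{-\epsilon u_0}\sigma_2[u_0]\le\min\psi$. We consider the family
\be\label{l.4}
\sigma_2[u]=e^{\epsilon u}\big((1-\tau)\psi_0+\tau\psi\big),\qquad u|_{\Sigma_+}=0,\qquad0\le\tau\le1.
\ee
In this section and the next, $u\in C^\infty(\ol\Omega_+)$ is an admissible solution of \eqref{l.4}. Constants may depend on $\epsilon$, but not on $\tau$.

\subsection{$C^0$ estimates}

\begin{lemma}\label{c0}
We have $-C\le u\le0$ in $\Omega_+$, and $u\ge\underline u$ near $\Sigma_+$. If $\tau=1$, then $u\le C_1-c_1/\epsilon$ on $\Omega_-$, with $C_1$ independent of $\epsilon$.
\end{lemma}
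\begin{proof}
Since $H>0$, $u$ has no interior maximum, so $u\le0$. At a positive maximum of $u_0-u$ we have $\sigma_2[u]\ge\sigma_2[u_0]\ge c$. This bounds $e^{\epsilon u}$ from below at that point, and hence bounds $u$ from below everywhere. At a positive maximum of $\underline u-u$ we would have $\sigma_2[u]>\psi$, contrary to \eqref{l.4}.

Finally let $\tau=1$. The function $u-\ol u$ attains an interior maximum in $\{\rho_-<d\}$. At that point \eqref{l.3} gives $e^{\epsilon u}<e^{-c_1}$. Hence $u\le\ol u-\min\ol u-c_1/\epsilon$.
\end{proof}

\subsection{$C^1$ estimates}
By Lemma \ref{c0}, the graph satisfies \eqref{p.1}, with $\partial_t\Psi\ge0$. The field $\partial_t$ is parallel and $v=-\li\partial_t,\nu\ri$, so $\nabla v=-A\nabla t$. Differentiate once more and use the Codazzi equation, together with $\nabla t=\partial_t+v\nu$ and the fact that the ambient curvature tensor annihilates $\partial_t$. This gives
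\be\label{l.5}
Lv+Pv=-\partial_t\Psi+O(Hv+|\nabla v|).
\ee
Thus \emph{the graph is $\Lambda$-stable}, with $\Lambda$ controlled by the bounds in \eqref{p.1}. The interior part of the next proof follows Korevaar \cite{Ko}.

\begin{lemma}\label{c1}
We have $|Du|\le C$ in $\Omega_+$, and $\partial u/\partial\rho_+\ge c$ on $\Sigma_+$.
\end{lemma}
\begin{proof}
On $\Sigma_+$ the gradient is bounded, because $\underline u\le u\le0$. Suppose $\lambda t-\log v$ has an interior maximum on $G$. At that point $A\nabla t=-\lambda v\nabla t$, so $|\nabla t|_T^2\ge H|\nabla t|^2$. By \eqref{p.8} and \eqref{p.4},
\[
0\ge\lambda Lt-L\log v\ge\tfrac12\lambda^2H|\nabla t|^2-C(1+\lambda)H.
\]
For large $\lambda$ this gives $1-v^2=|\nabla t|^2\le3/4$ at that point. Since $u$ is bounded, $v\ge c$ everywhere.

Now put $a^{ij}=\delta_{ij}-v^2u_iu_j$. Then $a^{ij}u_{ij}=H/v\ge c$. By the maximum principle $u\le c'w$ for a small $c'>0$, which gives the second assertion.
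\end{proof}

\section{Second order estimates}\label{sec4}

The boundary estimate adapts the method of Ivochkina \cite{Iv}.

\begin{lemma}\label{c2b}
We have $|D^2u|\le C$ on $\Sigma_+$.
\end{lemma}
\begin{proof}
Write $\rho=\rho_+$. Near $x_0\in\Sigma_+$, choose orthonormal fields $Z_1,\dots,Z_n$ tangent to the level sets of $\rho$. The functions $f_\alpha=Z_\alpha u=\li Z_\alpha,\nu\ri/v$ are bounded and vanish on $\partial G$. By \eqref{p.5},
\begin{gather*}
Lf_\alpha+2T(\nabla\log v,\nabla f_\alpha)=O(\sqrt{PH}),\qquad|\nabla\log v|_T\le C\sqrt P,\\
\nabla f_\alpha=v^{-1}A(Z_\alpha+f_\alpha\partial_t)+O(1).
\end{gather*}
The vectors $Z_\alpha+f_\alpha\partial_t$ span a hyperplane of $TG$, and their Gram matrix is at least the identity. The trace of $ATA$ on any hyperplane is at least $P-\max_iT_i\kappa_i^2$. This is at least $cP-CH$, because $T_1\kappa_1^2\ge cH\mu^2$ and $\sum_{i\ge2}T_i\kappa_i^2\ge\frac14H(\mu^2-1)$. Hence $\sum_\alpha|\nabla f_\alpha|_T^2\ge cP-CH$.

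It follows that $\Xi=\pm f_\beta+\sum_\alpha f_\alpha^2$ satisfies
\[
L\Xi\ge cP-CH-C\sqrt P\,|\nabla\Xi|_T\ge-CH-C_2|\nabla\Xi|_T^2.
\]
Since $\Xi$ is bounded,
\be\label{s.1}
L(e^{C_2\Xi}-1)\ge-CH.
\ee

Next we build a barrier. As $\Sigma_+$ is admissible, there are $K_1,c_2>0$ such that the form $\ol\nabla^2\rho+K_1d\rho^2-c_2\ol g$ on $N\times\R$ lies in $\Gamma_3$ near $\Sigma_+\times\R$. Its restriction $S$ to $TG$ then lies in $\Gamma_2$, so $T^{ij}S_{ij}\ge H\tr S-|A||S|\ge0$. On $G$ we have $|\nabla\rho|\ge v\geq c$, so $|\nabla\rho|_T^2\ge c/H$. For large $K$ and $-1/(4K)\le\rho\le0$, formula \eqref{p.4} now gives
\[
L(\rho+K\rho^2)\ge c_2H+cK/H-C\ge\tfrac12c_2H.
\]
Fix such a $K$, and put $\Theta_0=\rho+K\rho^2-\delta\operatorname{dist}(x,x_0)^2$ with $\delta$ small. Consider the part of $G$ over a small ball about $x_0$. There $L\Theta_0\ge cH$ and $\Theta_0\le0$, and $\Theta_0\le-c$ over the boundary of the ball. By \eqref{s.1} and the maximum principle, $e^{C_2\Xi}-1+C\Theta_0\le0$, with equality at $x_0$. Using both signs in $\Xi$, we obtain $|\partial_\rho f_\beta|\le C$ at $x_0$.

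This bounds the mixed second derivatives. The tangential ones equal $u_\rho$ times the second fundamental form of $\Sigma_+$. In an orthonormal frame of $G$ with $e_\alpha=Z_\alpha$, the equation therefore reads $h_{mm}\sum_\alpha h_{\alpha\alpha}=O(1)$. By Lemma \ref{c1}, $\sum_\alpha h_{\alpha\alpha}=vu_\rho H_{\Sigma_+}\ge c$. So $h_{mm}$ is bounded too.
\end{proof}

\begin{lemma}\label{solve}
For every $\epsilon>0$, problem \eqref{l.1} has an admissible solution in $C^\infty(\ol\Omega_+)$.
\end{lemma}
\begin{proof}
Choose $\lambda>1$ and $\delta>0$ with $\lambda\ge1+\delta$ and $\theta\lambda\le1-\delta$. This is possible because $\theta<1$. Let $b$ be as in Lemma \ref{weight}, with $\Theta=\Phi$. At an interior maximum of $b-\lambda\log v$, inequalities \eqref{p.16} and \eqref{p.8} give
\[
0\ge\lambda(1-\delta-\theta\lambda)|\nabla\log v|_T^2+(\lambda-1-\delta)P+(K-\lambda C_\delta)H-C.
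\]
Taking $K$ large bounds $H$ at that point. Together with Lemmas \ref{c0}, \ref{c1} and \ref{c2b}, this gives $|u|_{C^2}\le C$ for all admissible solutions of \eqref{l.4}.

The equation, written for $\sigma_2^{1/2}$, is then uniformly elliptic and concave in $D^2u$. The Evans--Krylov and Schauder estimates up to the boundary \cite[Chapter 17]{GT} bound all higher derivatives. The linearized operator has a negative zeroth order coefficient, so it is invertible. The continuity method, started at $u_0$, gives the solution.
\end{proof}

\section{Existence}\label{sec5}

\begin{theorem}\label{exist}
Let $N^{n+1}$ be a Riemannian manifold, $n\ge3$. Let $\Omega_-\Subset\Omega_+\Subset N$ be nonempty open sets with smooth boundaries, and suppose that $\ol\Omega_+$ carries a smooth function with positive definite Hessian. Let $\psi$ be a smooth positive function on the unit tangent bundle over $\ol\Omega_+\setminus\Omega_-$ that satisfies \eqref{i.2} and \eqref{i.3}.

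Then there are an open set $\Omega$ with $\Omega_-\subset\Omega\subset\Omega_+$ and a compact set $S\subset\partial\Omega$ with the following properties.
\begin{enumerate}
\item[(i)] Near each point of $\partial\Omega\setminus S$, the set $\Omega$ is a smooth domain whose boundary is admissible and satisfies \eqref{i.1} for the outer normal.
\item[(ii)] If $n\le6$, then $S$ is empty. So $\partial\Omega$ is a smooth closed embedded solution.
\item[(iii)] If $n\ge7$, then $S$ has Hausdorff dimension at most the number $d_n$ in \eqref{i.4}.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $U=\ol\Omega_+\setminus\Omega_-$. Choose a smooth function $\lambda$ that equals $-1$ on $\Sigma_+$ and $1$ on $\Sigma_-$. Then $\psi_j=e^{\lambda/j}\psi$ satisfies the barrier conditions strictly. By Lemmas \ref{solve} and \ref{c0}, there are $\epsilon_j\le j^{-2}$ and admissible functions $u_j$ such that $u_j=0$ on $\Sigma_+$, $u_j<-j$ on $\Omega_-$, and $\sigma_2[u_j]=e^{\epsilon_ju_j}\psi_j$ on $U$.

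\emph{Step 1. Choice of height.} For large $j$, the interval $(-j,0)$ contains at least $j/(4R)$ disjoint intervals of length $2R$. For one of them, say $(t_j-R,t_j+R)$, the set $V_j=\{|u_j-t_j|<R\}$ has volume $O(1/j)$. Let $G_j$ be the graph of $u_j-t_j$ over $V_j$. It is properly embedded in $U\times(-R,R)$ and has no boundary. It satisfies \eqref{p.1} with
\[
\Psi_j=e^{\epsilon_j(t+t_j)}\psi_j\longrightarrow\psi\quad\text{in }C^\infty.
\]
By \eqref{l.5}, the $G_j$ are $\Lambda$-stable with $\Lambda$ independent of $j$.

Multiply $\dv(vDu_j)=H>0$ by $\min\{(u_j-t_j+R)_+,2R\}$ and integrate over $\Omega_+$. This gives $\int_{V_j}v|Du_j|^2\le2R|\Sigma_+|$. Since $v^{-1}=v|Du_j|^2+v$, we obtain
\be\label{e.1}
|G_j|\le2R|\Sigma_+|+|\Omega_+|,\qquad\int_{G_j}v=|V_j|\to0.
\ee

\emph{Step 2. The singular set.} Pass to a subsequence along which $G_j$ converges locally in the Hausdorff sense to a relatively closed set $G_\infty\subset U\times(-1,1)$. By Theorem \ref{main}(i) and \eqref{e.1}, we may also assume that for each rational $s\in(2,2+4/\sqrt m)$ the measures $PH^s\,d\mathrm{vol}_{G_j}$ converge weakly in $\{|t|<1\}$ to a finite measure $\mathfrak m_s$.

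Let $\mc S$ be the set of points of $G_\infty$ that have no neighborhood in which the curvature of $G_j$ is bounded uniformly in $j$. It is relatively closed. Let $a\ge1$ and $a>m-\frac{ms}{m-3}$. By Theorem \ref{main}(ii),
\[
r^{-a}\,\mathfrak m_s(\ol B_r(X))\to\infty\quad\text{as }r\to0,\quad\text{for every }X\in\mc S.
\]
Hence $\mc H^a(\mc S)=0$, by \cite[2.10.19]{Fe}. Letting $s$ increase, we see that this holds whenever $a\ge1$ and $a>d_n+1$. By the slicing inequality \cite[2.10.25]{Fe}, for each such $a$ almost every horizontal slice of $\mc S$ has $\mc H^{a-1}$ measure zero.

If $n\le6$, then $d_n<0$ and we may take $a=1$. So there is $t_0\in(-1,1)$ for which the slice $\mc S\cap\{t=t_0\}$ is empty. If $n\ge7$, there is $t_0$ for which it has dimension at most $d_n$.

\emph{Step 3. The regular set.} Let $X\in G_\infty\setminus\mc S$. Near $X$, each $G_j$ is a union of graphical sheets with uniform $C^2$ bounds. Their number is bounded by \eqref{e.1}. The Evans--Krylov and Schauder estimates show that, along a subsequence, the sheets converge smoothly to admissible solutions of $\sigma_2=\psi$.

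We claim that only one limit sheet passes through $X$, counted with multiplicity. The sheets of $G_j$ are disjoint, so all limit sheets through $X$ are tangent there. Suppose there are at least two, and consider two consecutive corresponding sheets of $G_j$. The region between them lies over $\ol\Omega_+$. This is true even if $X\in\Sigma_+\times\R$, since then the limit sheets are tangent to $\Sigma_+\times\R$ and lie on the same side of it. Passing to a subsequence, we have one of two cases.

Case A. The region lies above the graph of $u_j-t_j$. Then the normals of both sheets point out of it. Both limit sheets have $H>0$, so the width of the region between them has negative Laplacian at $X$. This is impossible, because the width is nonnegative and vanishes at $X$.

Case B. The region lies below the graph. Extend the normal of the whole graph to $\ol\Omega_+\times\R$ by vertical translation. The resulting unit vector field has divergence $H>0$, and on the two sheets it points into the region. Apply the divergence theorem to the part of the region over a disc of radius $r$ in the common tangent plane. It shows that the area of the two sheets is at most the lateral area. As $j\to\infty$ this gives $cr^m\le Cr^{m+1}$, which is false for small $r$.

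This proves the claim. Thus $G_\infty\setminus\mc S$ is a smooth embedded hypersurface, and the convergence to it has multiplicity one. By \eqref{e.1}, $v=0$ on it. So it is locally the product of $\R$ with an admissible solution of \eqref{i.1} in $N$.

\emph{Step 4. The domain.} Let $M=\{x:(x,t_0)\in G_\infty\}$, a compact subset of $U$. On a compact subset of $\ol\Omega_+\setminus M$, the function $u_j-t_j-t_0$ has no zeros for large $j$. After passing to a diagonal subsequence, it eventually has a fixed sign at the points of each component of $\ol\Omega_+\setminus M$. Let $\Omega$ be the union of the components where this sign is negative. The sign is positive on $\Sigma_+$ and negative on $\Omega_-$. Hence $\Omega$ is open, $\Omega_-\subset\Omega\subset\Omega_+$, and $\partial\Omega\subset M$.

Let $x\in M$ with $(x,t_0)\notin\mc S$. By Step 3, near $x$ the level sets $\{u_j=t_j+t_0\}$ converge smoothly to $M$ with multiplicity one. So $\Omega$ lies on exactly one side of $M$ there, and $\nu$ is its outer normal. The theorem follows with $S=\{x\in\partial\Omega:(x,t_0)\in\mc S\}$.
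\end{proof}

Taking $\Sigma_\pm$ to be concentric spheres in a space form removes the monotonicity assumption from the existence assertion of \cite{SX} when $n\le6$, provided non-starshaped solutions are allowed. The dependence on $\nu$ also lets us prescribe the intrinsic scalar curvature in a curved ambient space.

\begin{corollary}
Let $N^{n+1}$ be a Cartan--Hadamard manifold, $3\le n\le6$, and let $\Omega_-\Subset\Omega_+$ be nonempty bounded smooth domains. Let $f$ be a smooth positive function. Suppose that $\Sigma_+$ is admissible with scalar curvature at least $f$, and that $\Sigma_-$ has scalar curvature at most $f$. Then there is a smooth closed embedded hypersurface between them whose scalar curvature equals $f$.
\end{corollary}
\begin{proof}
By the Gauss equation, the scalar curvature is $\ol{\mathrm{Scal}}-2\ol{\mathrm{Ric}}(\nu,\nu)+2\sigma_2$. Apply Theorem \ref{exist} with $2\psi=f-\ol{\mathrm{Scal}}+2\ol{\mathrm{Ric}}(\nu,\nu)\ge f>0$.
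\end{proof}

\begin{remark}\label{example}
Concentric spherical barriers do not force the existence of a radial graph. Let $M_0\subset\R^{n+1}$ be admissible, nonconvex, and strictly starshaped about some point. An example is a capped cylinder over $\mathbb S^{n-1}$ with a slight waist. Put the origin at an interior point about which $M_0$ is not starshaped.

Foliate the exterior of $M_0$ by its dilates about the first point. Continue this foliation smoothly inwards until it reaches a small sphere $|X|=R_1$. Choose $\psi(X)>0$ equal to $\sigma_2$ of the leaf through $X$ on $M_0$, larger than this inside $M_0$, and smaller outside. We may take $\psi$ so small on a large sphere $|X|=R_2$ that the two spheres are barriers. Comparison with the innermost and outermost leaves that meet a solution shows that $M_0$ is the only admissible solution bounding a domain between the two balls.
\end{remark}

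\end{document}
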